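\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{Simulating split cuts by Chv\'atal--Gomory cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One split cut can do the work of exponentially many Chv\'atal--Gomory cuts. We show that this never happens in 0/1 programming. Every split cut for a compact convex set in $[0,R]^n$ can be derived with $O(n^2R)$ Chv\'atal--Gomory cuts, whatever its coefficients, and this bound is tight in both $n$ and $R$. The two families of cuts therefore give polynomially equivalent proofs when the variables have polynomial range. For larger ranges the equivalence fails, even for proofs of infeasibility.
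\end{abstract}

\section{Introduction}\label{sec:intro}

A cutting-plane method solves an integer program by adding valid inequalities to a relaxation until the answer can be certified by linear programming. The two standard families of such inequalities are the Chv\'atal--Gomory (CG) cuts \cite{Gom,Chv} and the more general split cuts \cite{CKS}, which include Gomory's mixed-integer cuts, mixed-integer rounding cuts and lift-and-project cuts (see \cite{CCZ}). In this paper we determine how much stronger the second family is than the first.

Call an affine function on $\R^n$ \emph{integral} if its coefficients, including the constant term, are integers. Let $Q\subseteq\R^n$ be a compact convex set and let $f$ be an affine function. The inequality $f\le0$ is a \emph{CG cut} for $Q$ if $f$ is integral and $f<1$ on $Q$. It is a \emph{split cut} for $Q$ if there is an integral function $\pi$ such that
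\[
0<\pi(x)<1\qquad\text{for every $x\in Q$ with $f(x)>0$.}
\]
A CG cut is a split cut with $\pi=f$. A \emph{CG proof} of \emph{length} $\ell$ from $Q$ is a sequence of inequalities $g_1\le0,\dots,g_\ell\le0$ such that $g_i\le0$ is a CG cut for $Q_{i-1}$, where $Q_0=Q$ and $Q_i=\{x\in Q_{i-1}:g_i(x)\le0\}$. It proves every inequality that is valid for $Q_\ell$, and it is a \emph{refutation} if $Q_\ell=\varnothing$. \emph{Split proofs} are defined in the same way.

Adding all CG cuts at once gives the \emph{CG closure}, whose $\ell$-th iterate we denote by $Q^{(\ell)}$. An inequality with a CG proof of length $\ell$ is valid for $Q^{(\ell)}$. The \emph{CG rank} $r(Q)$ of a rational polytope is the least $\ell$ such that $Q^{(\ell)}=\conv(Q\cap\Z^n)$. The \emph{split rank} $s(Q)$ is defined likewise.

In general the two families are far apart. For the triangle with vertices $(0,0)$, $(0,1)$ and $(t,1/2)$, the inequality $x_1\le0$ is a single split cut, but the CG rank is at least $t$. Conforti, Del Pia, Di Summa and Faenza \cite{RSR} characterized the integer hulls that admit relaxations of arbitrarily large split rank. By comparing with the analogous result for the CG rank \cite{RCG}, they pointed out a gap between the two procedures. The triangle, however, is exponentially long in terms of its encoding length. It says nothing about 0/1 problems, for which it has been unknown, as far as we are aware, whether split proofs can be superpolynomially shorter than CG proofs. Our main result shows that they cannot, and gives the exact order of the gap.

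\begin{theorem}\label{th:main}
Let $n$ and $R$ be positive integers.
\begin{enumerate}[\upshape(i)]
\item Every split cut for a compact convex set $Q\subseteq[0,R]^n$ has a CG proof from $Q$ of length at most $110(n+1)(nR+1)$.
\item There is an absolute constant $\gamma>0$ such that, for all sufficiently large $n$ and all $R$, some rational polytope $Q\subseteq[0,R]^n$ of split rank one has a split cut that is not valid for $Q^{(\floor{\gamma n^2R})}$.
\end{enumerate}
\end{theorem}

A split proof of length $\ell$ from a subset of $[0,1]^n$ can thus be replaced by a CG proof of length $O(n^2\ell)$. No assumption is made on the coefficients of the cuts or of the splits. The theorem also shows that the largest ratio $r(Q)/s(Q)$ over the non-integral rational polytopes in $[0,R]^n$ is $\Theta(n^2R)$.

For rational data the conversion can be carried out efficiently, so the two proof systems are also equivalent when size is measured in bits.

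\begin{theorem}\label{th:poly}
There is an algorithm that receives a rational system describing a polytope $Q\subseteq[0,R]^n$ and a rational split proof from $Q$, together with its functions $\pi$, and returns a CG proof of the same inequalities. Its running time is polynomial in $R$ and in the encoding length of the input.
\end{theorem}

The dependence on $R$ cannot be removed for refutations either. The triangle does not show this, because in fixed dimension every polytope without integer points has a CG refutation of bounded length \cite{CCT}.

\begin{theorem}\label{th:sep}
For all integers $m,M\ge2$, the polytope
\[
P_{m,M}=\Big\{(y,w)\in[0,1]^m\times\R^m:\ w_j\le My_j,\ \ w_j\le M(1-y_j)\ \text{ for all $j$},\quad \sum_{j=1}^mw_j\ge1\Big\}
\]
has a split refutation of length $m$, while each of its CG refutations has length at least
\[
\min\left\{\frac{2^m}{m+1}-1,\ \frac{M-2}{4m}\right\}.
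\]
\end{theorem}

All variables of $P_{m,M}$ are integer, and their range is at most $mM$. The gap is therefore superpolynomial as soon as the range is, and it is exponential for $M=2^m$.

Part (i) of Theorem~\ref{th:main} is a special case of the following statement. It says that an inequality has a short proof whenever its violation has a short refutation.

\begin{theorem}\label{th:general}
Let $Q\subseteq[0,R]^n$ be a compact convex set, let $f$ be an affine function, and let $q\ge0$ be an integer. Assume that every compact convex subset of $\{x\in Q:f(x)>0\}$ has a CG refutation of length at most $q$. Then $f\le0$ has a CG proof from $Q$ of length at most $55(q+1)(n+1)(nR+1)$.
\end{theorem}

As we show in Sect.~\ref{sec:concl}, this extends the simulation to cuts from lattice-free sets of fixed dimension and to branch-and-cut. It also yields exponential lower bounds for these methods.

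Cuts justified by refuting their violation were studied by Dey and Pokutta \cite{DP}. The classical way to derive such a cut lowers its right-hand side one unit at a time \cite{CCT,CCH}, which can take exponentially many steps when the coefficients are large. A similar restriction appears in the quasi-polynomial simulation of branching proofs with small coefficients by Fleming et al.~\cite{FGI}; see also \cite{DT,BCDJ} for comparisons of branching and cutting. Pudl\'ak \cite{Pud} proved exponential lower bounds on the length of CG refutations in the cube, and Dash \cite{Dash} extended them to split refutations by a separate interpolation argument.

Ranks are better understood than lengths. The largest CG rank in $[0,1]^n$ is $\Theta(n^2)$, by the lower bound of Rothvo\ss\ and Sanit\`a \cite{RS} and the recent upper bound of Del Pia \cite{DelPia}, which improves on Eisenbrand and Schulz \cite{ES}. Bhardwaj and Narayanan \cite{BN} have shown that the split rank is polynomial in the encoding length. Upper bounds on ranks do not give Theorem~\ref{th:main}(i), since one closure may involve exponentially many cuts.

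Our proofs borrow from this work. Deriving an inequality through finer and finer integer approximations is the method of \cite{ES}. The free choice of a scale in each window, and the volume argument that bounds the total error, are due to Del Pia \cite{DelPia}. We combine them with approximation modulo a growing rational subspace, in the spirit of Frank and Tardos \cite{FT}, and this removes all dependence on the coefficients. The proof of Theorem~\ref{th:main}(ii) follows the strategy of \cite{RS}, where the case $R=1$ is implicit.

Sect.~\ref{sec:basics} collects notation and known facts, and Sect.~\ref{sec:points} contains two lemmas on Diophantine approximation. Theorem~\ref{th:general} and Theorem~\ref{th:main}(i) are proved in Sect.~\ref{sec:upper}, Theorem~\ref{th:main}(ii) in Sect.~\ref{sec:lower}, and Theorem~\ref{th:poly} in Sect.~\ref{sec:poly}. In Sect.~\ref{sec:mixed} we derive Theorem~\ref{th:sep} from an analogy with mixed-integer sets. Further consequences are given in Sect.~\ref{sec:concl}.

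\section{Basic facts}\label{sec:basics}

\subsection{Affine functions}

We identify $f(x)=c_0+c_1x_1+\dots+c_nx_n$ with the vector $(c_0,\dots,c_n)\in\R^{n+1}$. The integral functions then form the lattice $\Lambda=\Z^{n+1}$, and a linear subspace is \emph{rational} if it is spanned by elements of $\Lambda$. Put
\[
N=n+1,\qquad D=nR+1,\qquad \|f\|=|c_0|+R\sum_{i=1}^n|c_i|.
\]
The symbol $\dist$ always refers to this norm. We have $|f|\le\|f\|$ on $[0,R]^n$. If all coefficients of $f$ lie in $[-\sigma,\sigma]$, then $\|f\|\le\sigma D$. In particular, $\dist(f,\Lambda)\le D/2$ for every $f$.

\subsection{Some properties of CG proofs}

A CG cut or a split cut for $Q$ is also one for every compact convex subset of $Q$. Hence proofs can be restricted to subsets and concatenated. The next lemma is the familiar lifting of CG cuts from a face (see \cite{CCT} and \cite[Chapter~23]{Sch}).

\begin{lemma}\label{lem:lift}
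Let $Q$ be a compact convex set and let $g$ be an integral function with $g\le1$ on $Q$. If the face $F=\{x\in Q:g(x)=1\}$ has a CG refutation of length $q$, then $g\le0$ has a CG proof from $Q$ of length $q+1$.
\end{lemma}

\begin{proof}
Let $h\le0$ be a CG cut for $F$. The set $\{x\in Q:h(x)\ge1\}$ is compact and misses $F$, so $g$ is bounded away from $1$ on it. For a large integer $M$ we therefore have $h+M(g-1)<1$ on all of $Q$. Thus $h+M(g-1)\le0$ is a CG cut for $Q$, and it coincides with $h\le0$ where $g=1$. Lifting the $q$ cuts of the refutation in turn, we reach a set on which $g<1$. For this set, $g\le0$ is a CG cut.
\end{proof}

Applying the lemma to $g-m+1,\ g-m+2,\dots,\ g-b$ gives the following.

\begin{corollary}\label{cor:descent}
Let $Q$, $f$ and $q$ satisfy the hypothesis of Theorem~\ref{th:general}. Let $g$ be integral and let $b\le m$ be integers. Assume that $g\le m$ on $Q$, and that $f(x)>0$ for all $x\in Q$ with $g(x)\ge b+1$. Then $g\le b$ has a CG proof from $Q$ of length at most $(m-b)(q+1)$.
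\end{corollary}

\subsection{Convex sets without integer points}

By the Flatness Theorem (see \cite[Chapter~7]{Bar}), there is a polynomial $\omega$ with the following property. For every nonempty compact convex set $K\subseteq\R^k$ without integer points, some primitive vector $a\in\Z^k$ satisfies $\max_Kax-\min_Kax\le\omega(k)$. The next lemma is due to Cook, Coullard and Tur\'an \cite{CCT}. It is used only in Sect.~\ref{sec:concl}.

\begin{lemma}\label{lem:cct}
Every compact convex set $K\subseteq\R^k$ without integer points has a CG refutation of length at most $\varphi(k)$, where $\varphi(k)=(k+1)^{O(k)}$.
\end{lemma}

\begin{proof}
Put $\varphi(0)=0$. For $k\ge1$, take $a$ as above and add the cut $ax\le\floor{\max_Kax}$. At most $\omega(k)+1$ hyperplanes $ax=\beta$ with $\beta\in\Z$ meet $K$, and each of them is unimodularly equivalent to $\R^{k-1}$. Remove them in decreasing order of $\beta$ by Lemma~\ref{lem:lift}. This gives $\varphi(k)\le1+(\omega(k)+1)(\varphi(k-1)+1)$.
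\end{proof}

\section{On integer points close to a line}\label{sec:points}

We need to know how well the multiples $tf$ of a vector are approximated by integer vectors as $t$ runs through many scales. The first lemma shows that the total error is bounded, however many scales there are. When all subspaces are $\{0\}$, it is essentially the multiscale form of Dirichlet's theorem from \cite{DelPia}.

\begin{lemma}\label{lem:scales}
Let $f\in\R^N$ and let $V_1\subseteq\dots\subseteq V_p$ be rational subspaces. Let $T_1,\dots,T_p$ be positive numbers with $T_{k+1}\ge3T_k$ for $k<p$. Define
\[
\eps_k=\min\{\dist(tf,\Lambda+V_k):T_k\le t\le3T_k\}.
\]
Then, for $0<\sigma\le D$, at most $N\log_2(D/\sigma)$ indices $k$ satisfy $\eps_k>\sigma$. Moreover, $\sum_k\eps_k\le\frac54ND$.
\end{lemma}

\begin{proof}
Put $T_{p+1}=3T_p$, $V_{p+1}=V_p$ and $C=[0,\sigma/D]^N$. Let $\mu$ be the uniform probability measure on the torus $\R^N/\Lambda$, and let $A_k$ be the image in the torus of
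\[
\{tf:0\le t\le T_k\}+C+V_k .
\]
These sets increase with $k$, and $\mu(A_1)\ge(\sigma/D)^N$.

Both $A_k$ and its translate by $2T_kf$ are contained in $A_{k+1}$. If they intersect, then $tf\in\Lambda+V_k+(C-C)$ for some $t\in[T_k,3T_k]$, and so $\eps_k\le\sigma$. Hence $\mu(A_{k+1})\ge2\mu(A_k)$ whenever $\eps_k>\sigma$. The first assertion follows from $\mu(A_{p+1})\le1$. Since every $\eps_k$ is at most $D/2$, we also get
\[
\sum_k\eps_k=\int_0^{D/2}|\{k:\eps_k>\sigma\}|\,d\sigma\le N\int_0^{D/2}\log_2\frac D\sigma\,d\sigma=\frac{ND}2\Big(1+\frac1{\ln2}\Big)\le\frac54ND.\qedhere
\]
\end{proof}

In the opposite direction, a random vector is badly approximated on linearly many scales. An estimate of this kind is also used in \cite{RS}.

\begin{lemma}\label{lem:bad}
For every $m\ge8$ there is $\alpha\in[0,1]^m$, with $2^m\alpha\in\Z^m$, such that $\|t\alpha-z\|_1\ge m/256$ for all $z\in\Z^m$ and all $t\in[1/2,2^{m-8}]$.
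\end{lemma}

\begin{proof}
Choose $\beta$ uniformly in $[0,1]^m$. For fixed $t\ge1/2$, the number $t\beta_j$ is within $1/64$ of an integer with probability at most $\ceil t/(32t)\le1/16$. This happens for at least $m/2$ indices $j$ with probability at most $2^m16^{-m/2}=2^{-m}$. The interval $[1/2,2^{m-8}]$ contains fewer than $2^m$ multiples of $2^{-8}$. So we can fix $\beta$ such that, for each of these multiples $t_0$, more than $m/2$ of the numbers $t_0\beta_j$ are farther than $1/64$ from $\Z$.

Round the entries of $\beta$ down to multiples of $2^{-m}$ to obtain $\alpha$. Given $t$, choose $t_0$ with $|t-t_0|\le2^{-8}$. Then $|t\alpha_j-t_0\beta_j|\le t2^{-m}+2^{-8}\le1/128$. Thus more than $m/2$ of the numbers $t\alpha_j$ are farther than $1/128$ from $\Z$.
\end{proof}

\section{Proof of the upper bound}\label{sec:upper}

Theorem~\ref{th:main}(i) follows from Theorem~\ref{th:general} with $q=1$. Indeed, let $f\le0$ be a split cut with function $\pi$, and let $K$ be a compact convex subset of $\{x\in Q:f(x)>0\}$. Then $0<\pi<1$ on $K$, so the single CG cut $\pi\le0$ refutes $K$.

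We now prove Theorem~\ref{th:general}. In this section $Q$ denotes the current set, which shrinks as cuts are added. The hypothesis of the theorem is preserved when this happens.

\subsection{Outline of the proof}

We keep a list $g_1,\dots,g_j$ of integral functions. Let $V$ be their linear span and let $\eta=\dist(f,V)$. The list satisfies the invariant
\begin{equation}\label{eq:inv}
g_1,\dots,g_j\le0\ \text{ on $Q$},\qquad f=\sum_{i=1}^ja_ig_i+\rho\quad\text{with $\|\rho\|=\eta$ and all $a_i\ge4\eta$}.
\end{equation}
The empty list satisfies \eqref{eq:inv} with $\rho=f$. The invariant implies $f\le\eta$ on $Q$, so we are done when $\eta=0$.

Where $f$ is nonnegative, \eqref{eq:inv} forces all the $g_i$ to be close to zero. It is therefore enough to approximate multiples of $f$ modulo $V$. The following claim makes this precise.

\begin{claim}\label{cl:step}
Assume that \eqref{eq:inv} holds with $\eta>0$, and that $f\le h$ on $Q$, where $h\ge0$. Let $t>1/(2\eta)$, $z\in\Lambda$ and $e=\dist(tf-z,V)$. Then there is an integral function $g\in z+V$ of the form
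\begin{equation}\label{eq:g}
g=tf+r-\sum_{i=1}^j\alpha_ig_i,\qquad \|r\|=e,\quad 1\le\alpha_i<2,
\end{equation}
such that $g\le\floor{e+1/2}$ has a CG proof from $Q$ of length at most $(th+2)(q+1)$. After this proof, $tf\le2e+1/2$ holds on the current set.
\end{claim}

\begin{proof}
Write $z=tf+r+v$ with $v\in V$ and $\|r\|=e$. Adding suitable integer multiples of $g_1,\dots,g_j$ to $z$ gives \eqref{eq:g}.

Let $G=-(g_1+\dots+g_j)$, which is nonnegative on $Q$. By \eqref{eq:inv} we have $f\le-4\eta G+\eta$ on $Q$, that is, $2G\le1/2-f/(2\eta)$. Together with \eqref{eq:g}, this shows that on $Q$
\begin{equation}\label{eq:sandwich}
tf-e\ \le\ g\ \le\ tf+e+2G\ \le\ \Big(t-\frac1{2\eta}\Big)f+e+\frac12 .
\end{equation}
The coefficient of $f$ on the right lies strictly between $0$ and $t$. Put $b=\floor{e+1/2}$ and $m=\floor{th+e+1/2}$. By \eqref{eq:sandwich}, $g\le m$ is a CG cut for $Q$, and every $x\in Q$ with $g(x)\ge b+1$ has $f(x)>0$. After adding this cut, Corollary~\ref{cor:descent} proves $g\le b$ with at most $(m-b)(q+1)\le(th+1)(q+1)$ more cuts. Finally, the left inequality in \eqref{eq:sandwich} gives $tf\le b+e\le2e+1/2$.
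\end{proof}

Starting from the empty list, we run the following procedure.

\begin{enumerate}
\item If $\eta=0$, stop. Otherwise set $T=1/\eta$ and $h=\eta$.
\item Choose $t\in[T,3T]$ and $z\in\Lambda$ minimizing $\dist(tf-z,V)$, and let $\eps$ be the minimum.
\item If $\eps>1/8$, apply Claim~\ref{cl:step} to $t$ and $z$. Set $h=(2\eps+1/2)/t$, replace $T$ by $3T$, and go to step~2.
\item If $\eps\le1/8$, let $V'=V+\R z$ and $\eta'=\dist(f,V')$. Choose $t^*\in[\frac79t,\frac75t]$ such that $\dist(t^*f-z,V)=t^*\eta'$. Apply Claim~\ref{cl:step} to $t^*$ and $z$, append the resulting function $g$ to the list, and go to step~1.
\end{enumerate}

The minimum in step~2 is attained, because $\Lambda+V$ is closed. Whenever step~2 is reached, we have $T\ge1/\eta$ and $f\le h$ on $Q$, by \eqref{eq:inv} or by Claim~\ref{cl:step}. In particular both $t$ and $t^*$ exceed $1/(2\eta)$, so the claim is applicable. It remains to prove two facts:
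\begin{enumerate}[(a)]
\item in step~4 the number $t^*$ exists, the dimension of $V$ increases, and \eqref{eq:inv} is restored;
\item the procedure stops after at most $55(q+1)ND$ cuts.
\end{enumerate}

\subsection{Proof of (a)}

Write $|u|=\dist(u,V)$, which is a seminorm. We have $|tf|=t\eta\ge1$ and $|tf-z|\le1/8$, so $|z|\ge7/8$. In particular $z\notin V$.

Let $\lambda\in\R$ minimize $|tf-\lambda z|$. The minimum equals $t\eta'$, and so
\begin{equation}\label{eq:jump}
t\eta'\le1/8 .
\end{equation}
By the triangle inequality $|z-\lambda z|\le1/4$, hence $5/7\le\lambda\le9/7$. The number $t^*=t/\lambda$ thus lies in $[\frac79t,\frac75t]$ and satisfies
\[
|t^*f-z|=t^*\eta'\le7/40<1/4 .
\]
Claim~\ref{cl:step} is applied with $e=t^*\eta'$. As $\floor{e+1/2}=0$, it proves $g\le0$. Since $g\in z+V$, the new list spans $V'$. Rearranging \eqref{eq:g}, we obtain
\[
f=\frac1{t^*}\,g+\sum_{i=1}^j\frac{\alpha_i}{t^*}\,g_i-\frac r{t^*}.
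\]
Here $\|r/t^*\|=\eta'$, and the coefficients of $g,g_1,\dots,g_j$ are at least $1/t^*\ge4\eta'$. This is \eqref{eq:inv} for the new list.

\subsection{Proof of (b)}

Let $T_k$, $V_k$, $\eps_k$ and $h_k$ be the values at the $k$-th execution of step~2. After step~3 we have $T_{k+1}=3T_k$. After step~4 the procedure either stops or continues with $T_{k+1}=1/\eta'\ge8T_k$, by \eqref{eq:jump}. So Lemma~\ref{lem:scales} applies to every finite initial part of the run.

By that lemma, step~3 finds $\eps_k>1/8$ at most $N\log_2(8D)$ times. By (a), step~4 is executed at most $N$ times. The procedure therefore stops, and since $D\ge2$ the number $p$ of iterations satisfies
\[
p\le N(4+\log_2D)\le\tfrac52ND .
\]

In iteration $k$, Claim~\ref{cl:step} is applied with a multiplier $t_k\le\frac75\cdot3T_k$. If this iteration follows step~1, then $h_k=1/T_k$ and $t_kh_k\le21/5$. If it follows step~3, then $h_k\le3(2\eps_{k-1}+1/2)/T_k$, and so $t_kh_k\le26\eps_{k-1}+7$. With $\eps_0=0$, iteration $k$ uses at most $(26\eps_{k-1}+9)(q+1)$ cuts in both cases. By Lemma~\ref{lem:scales}, the total is at most
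\[
(q+1)\Big(26\cdot\frac54ND+9\cdot\frac52ND\Big)=55(q+1)ND .
\]
This completes the proof of Theorem~\ref{th:general}.

\section{Proof of the lower bound}\label{sec:lower}

We prove Theorem~\ref{th:main}(ii). Small values of $R$ are covered by a known construction.

\subsection{The case $R<16$}

Rothvo\ss\ and Sanit\`a \cite[Theorem~1]{RS} give a polytope $Q\subseteq[0,1]^n$ of CG rank $\Omega(n^2)$ that is the convex hull of a set of 0/1 points and one fractional point. Let $x_i$ be a coordinate in which this point is fractional. The faces of $Q$ given by $x_i=0$ and $x_i=1$ are integral. Hence every inequality valid for $\conv(Q\cap\Z^n)$ is a split cut for $Q$, with $\pi=x_i$. So $s(Q)=1$, and one of these cuts is not valid for $Q^{(r(Q)-1)}$.

\subsection{The case $R\ge16$}

We work in dimension $n=2m+2$ with $m\ge128$. For odd $n$ we add a coordinate fixed to zero. Let $k=\floor{R/2}\ge8$, take $\alpha$ from Lemma~\ref{lem:bad}, and define
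\[
a=(a_0,\dots,a_{2m})=(1,2^{-1},\dots,2^{-m},\alpha_1,\dots,\alpha_m),\qquad H=\{x\in\R^{2m+1}:ax=0\}.
\]
Let $B$ be the convex hull of the integer points of $H\cap[-k,k]^{2m+1}$. The powers of two in $a$ ensure that $B$ fills most of this section of the box.

\begin{claim}\label{cl:base}
For every $g\in\R^{2m+1}$ we have $\max_Bgx\ge\frac k2\min_{t\in\R}\|g-ta\|_1$.
\end{claim}

\begin{proof}
We first show that for every $x\in H$ there is an integer point $z\in H$ with $\|z-x\|_\infty\le2$. Round $x_{m+1},\dots,x_{2m}$ one at a time, downwards if the error $\sum a_l(z_l-x_l)$ accumulated so far is positive and upwards otherwise. This error stays in $[-1,1]$, and $\sum_{l>m}a_lz_l\in2^{-m}\Z$. Next, for $i=m,\dots,1$, choose an integer $z_i$ with $|z_i-x_i|\le1$ whose parity makes $\sum_{l\ge i}a_lz_l$ a multiple of $2^{1-i}$. Finally put $z_0=-\sum_{l\ge1}a_lz_l\in\Z$. Then $z\in H$, and $|z_0-x_0|\le1+\sum_{i=1}^m2^{-i}\le2$.

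Let $e=\min_t\|g-ta\|_1$. By linear programming duality, $e=\max\{gx:x\in H,\ \|x\|_\infty\le1\}$. Let $x$ attain this maximum, and round $(k-2)x$ to $z$ as above. Then $z\in B$ and $gz\ge(k-2)e-2e\ge ke/2$.
\end{proof}

For $h\ge0$ let $p(h)=(h,0,\dots,0,1/2)\in\R^{2m+1}\times\R$, and define
\[
Q=\conv\big((B\times[0,1])\cup\{p(k/4)\}\big).
\]
An integer translate of $Q$ lies in $[0,R]^n$. The last coordinate ranges over $[0,1]$, and the faces of $Q$ on which it is integer are $B\times\{0\}$ and $B\times\{1\}$. Hence $s(Q)=1$ and $ax\le0$ is a split cut. This cut is violated by $p(h)$ for every $h>0$. Put $L=mk/512$, so that $L\ge2$.

\begin{claim}\label{cl:protect}
If $mk2^{-m}\le h\le k/4$ and $p(h)\in Q^{(i)}$, then $p(h')\in Q^{(i+1)}$ for $h'=(1-1/L)h$.
\end{claim}

\begin{proof}
The integral polytope $B\times[0,1]$ is contained in $Q^{(i)}$ and contains $p(0)$. So $p(h')\in Q^{(i)}$. Let $(g,g')\in\Z^{2m+1}\times\Z$ and let $\beta$ be the maximum of this linear function over $Q^{(i)}$. We must show that $g_0h'+g'/2\le\floor\beta$.

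If $g_0h\ge L$, then $g_0h'+g'/2\le g_0h+g'/2-1\le\beta-1$, and we are done. Assume that $g_0h<L$. The maximum of $(g,g')$ over $B\times[0,1]$ is an integer that lies between $\max_Bgx+g'/2$ and $\beta$. It is therefore enough to prove $g_0h'\le\max_Bgx$. This is clear if $g_0\le0$, so assume
\[
1\le g_0<L/h\le2^{m-9}.
\]
Let $t$ minimize $\|g-ta\|_1$ and let $e$ be the minimum. If $|g_0-t|\ge g_0/2$, then $e\ge g_0/2$, and Claim~\ref{cl:base} gives $\max_Bgx\ge kg_0/4\ge g_0h$. Otherwise $t\in[1/2,2^{m-8}]$. Then $e\ge m/256$ by Lemma~\ref{lem:bad}, and $\max_Bgx\ge mk/512=L>g_0h$.
\end{proof}

Let $h_i=(1-1/L)^ik/4$. Since $L\ge2$, we have $h_i\ge\exp(-2i/L)\,k/4$. By Claim~\ref{cl:protect} and induction, $p(h_i)\in Q^{(i)}$ for every
\[
i\le\frac L2\ln\frac{2^m}{4m}=\Omega(m^2k)=\Omega(n^2R).
\]
The cut $ax\le0$ is not valid for any of these closures, which proves Theorem~\ref{th:main}(ii).

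\section{Proof of the polynomial-time simulation}\label{sec:poly}

For Theorem~\ref{th:poly} we use plain bit scaling. The number of cuts then depends on the coefficients, but every cut is explicit.

Consider one cut $f\le0$ of the split proof, with its function $\pi$. Let $P$ be the polytope described by the input system and the earlier \emph{split} cuts. By induction, the CG proof built so far has led to a subset of $P$. Scale $f$ to be integral, and let $K$ be the least positive integer such that $2^K$ exceeds the absolute value of each coefficient of $f$. For $k=0,\dots,K$, let $g_k$ be obtained from $2^{-k}f$ by rounding every coefficient down.

We have $g_0=f$. The coefficients of $g_K$ lie in $\{-1,0\}$, and those of $g_k-2g_{k+1}$ lie in $\{0,1\}$. Hence on $[0,R]^n$
\[
g_K\le0,\qquad g_k\le2g_{k+1}+D,\qquad g_k\le2^{-k}f .
\]
So $g_{k+1}\le0$ implies $g_k\le D$. It now suffices to pass from $g_k\le m$ to $g_k\le m-1$, for $k=K-1,\dots,0$ and $m=D,\dots,1$.

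Let $P'=\{x\in P:g_k(x)\le m\}$. At the points of $P'$ with $g_k=m$ we have $f>0$, and thus $0<\pi<1$. By Cramer's rule and Hadamard's inequality, we can compute an integer $\Delta$ of polynomial encoding length such that the coordinates of each vertex of $P'$ have a common denominator at most $\Delta$. A vertex with $g_k<m$ then has $g_k\le m-1/\Delta$. With $M=\Delta\|\pi\|$, it follows that $\pi+M(g_k-m)<1$ at all vertices of $P'$. Therefore
\[
\pi+M(g_k-m)\le0
\]
is a CG cut for $P'$. It removes every point of $P'$ with $g_k=m$, and after it $g_k\le m-1$ is a CG cut.

The cut $f\le0$ is obtained after $2DK$ CG cuts. The polytopes $P'$ are defined directly from the input and do not involve the auxiliary cuts, so the encoding lengths do not accumulate. Multipliers certifying each cut can be found by linear programming. This proves Theorem~\ref{th:poly}.

\section{Connection with the mixed-integer case}\label{sec:mixed}

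A split cut may involve continuous variables, whereas a CG cut may not. An integer variable with a very large range behaves almost like a continuous one, because a CG cut that involves it is shallow. A related link between long relaxations and mixed-integer sets is described in \cite[Sect.~7]{RSR}. We use this idea to prove Theorem~\ref{th:sep}.

If $w$ is regarded as continuous, $P_{m,M}$ is an extended formulation of a cropped cube; formulations of this type appear in \cite{BDG,DT}. We compare it with
\[
C=\Big\{y\in[0,1]^m:\ \sum_{j\in J}y_j+\sum_{j\notin J}(1-y_j)\ge\frac12\ \text{ for all }J\subseteq\{1,\dots,m\}\Big\}.
\]
The following bound is a version of a result of Chv\'atal, Cook and Hartmann \cite{CCH}.

\begin{lemma}\label{lem:cropped}
Every CG refutation of $C$ has length at least $2^m/(m+1)-1$.
\end{lemma}

\begin{proof}
Let $g_1\le0,\dots,g_\ell\le0$ be a refutation. For each $i$, the description of $C$, the earlier cuts and the inequality $g_i\ge1$ form an infeasible system. The description of $C$ together with all the cuts is infeasible as well. By Helly's theorem, each of these $\ell+1$ systems has an infeasible subsystem with at most $m+1$ inequalities.

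Suppose that $(\ell+1)(m+1)<2^m$. Then the inequality indexed by some set $J$ occurs in none of the subsystems. Let $v$ be the vertex of the cube whose zero entries are indexed by $J$. It satisfies all other inequalities describing $C$. By induction on $i$, it violates $g_i\ge1$ and hence satisfies $g_i\le0$. But then $v$ satisfies the last subsystem, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sep}]
Each inequality $w_j\le0$ is a split cut with $\pi=y_j$, and these $m$ cuts contradict $\sum_jw_j\ge1$.

Let $g_1\le0,\dots,g_\ell\le0$ be a CG refutation with $\ell\le(M-2)/(4m)$, and let $Q_0=P_{m,M},Q_1,\dots,Q_\ell$ be the corresponding sets. Call a cut \emph{pure} if it does not involve $w$. Let $Y_i$ be the set of points of $[0,1]^m$ that satisfy the pure cuts among the first $i$ cuts, and define
\[
K_i=\Big\{(y,w):\ y\in Y_i,\quad w_j+i\le M\min\{y_j,1-y_j\}\ \text{ for all $j$},\quad\sum_{j=1}^m(w_j-i)\ge1\Big\}.
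\]

We show by induction that $K_i\subseteq Q_i$. We have $K_0=Q_0$ and $K_i\subseteq K_{i-1}$, so we only need to check that $g_i\le0$ on $K_i$. For a pure cut this holds by definition. Otherwise some $w_j$ has a nonzero integer coefficient in $g_i$. Given a point of $K_i$, change $w_j$ by $\pm1$ so that $g_i$ increases by at least one. The new point lies in $K_{i-1}\subseteq Q_{i-1}$, where $g_i<1$. Hence $g_i<0$ at the given point.

Now let $i\le\ell$ and $y\in Y_i\cap C$, and put $w_j=M\min\{y_j,1-y_j\}-i$. Then $\sum_j(w_j-i)\ge M/2-2m\ell\ge1$, so $(y,w)\in K_i$. Thus the projection of $Q_i$ onto the $y$-space contains $Y_i\cap C$. It follows that the pure cuts, in their order, form a CG refutation of $C$. Lemma~\ref{lem:cropped} gives $\ell\ge2^m/(m+1)-1$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

\subsection{On multi-row cuts and branch-and-cut}

Call $f\le0$ a \emph{$k$-dimensional cut} for $Q$ if there is a matrix $\Pi\in\Z^{k\times n}$ such that $f\le0$ holds on $\{x\in Q:\Pi x\in\Z^k\}$. This class contains the split cuts, the $k$-branch split cuts, and the intersection cuts from lattice-free sets in $\R^k$. See \cite{DD} for bounds on the corresponding ranks.

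For $Q\subseteq[0,1]^n$, a \emph{branch-and-cut refutation} is a binary tree whose root holds $Q$. At each node, cuts are added to the current set one at a time. The resulting set is either empty, or it is divided between two children by fixing a variable to $0$ and to $1$. The \emph{size} of the refutation is the total number of cuts and branchings.

\begin{corollary}\label{cor:multi}
Every $k$-dimensional cut for a compact convex set $Q\subseteq[0,R]^n$ has a CG proof of length at most $(k+1)^{O(k)}n^2R$. If $R=1$ and $Q$ has a branch-and-cut refutation of size $S$ with $k$-dimensional cuts, then $Q$ has a CG refutation of length at most $(k+1)^{O(k)}n^2S$.
\end{corollary}

\begin{proof}
Let $K$ be a compact convex subset of $\{x\in Q:f(x)>0\}$. Then $\Pi K$ contains no integer point, so Lemma~\ref{lem:cct} gives a CG refutation of $\Pi K$ of length at most $\varphi(k)$. Composing its cuts with $\Pi$ gives a CG refutation of $K$. Theorem~\ref{th:general} now yields the first assertion.

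For the second, we use induction on the tree and replace each cut by its CG proof. Suppose that a node branches on $x_i$, and that the children $x_i=0$ and $x_i=1$ have CG refutations of lengths $\ell_0$ and $\ell_1$. Lemma~\ref{lem:lift} proves $x_i\le0$ with $\ell_1+1$ cuts, and $\ell_0$ further cuts refute the node.
\end{proof}

Lower bounds for CG refutations thus carry over to all these methods. Pudl\'ak \cite{Pud} showed that, for some $\delta>0$ and infinitely many $n$, there is a polytope in $[0,1]^n$ with no integer points and with encoding length polynomial in $n$, all of whose CG refutations have length at least $2^{n^\delta}$. By Corollary~\ref{cor:multi}, branch-and-cut with $k$-dimensional cuts needs size $2^{\Omega(n^\delta)}$ on these polytopes for all $k\le n^{\delta/2}$, with no restriction on the coefficients. For split cuts we recover the exponential lower bound of Dash \cite{Dash}.

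\subsection{On optimality and infeasibility}

Let $Q\subseteq[0,R]^n$ be compact and convex, and let $c\in\Z^n$ and $\beta\in\Z$. Suppose that $\{x\in Q:cx\ge\beta+1\}$ has a CG refutation of length $q$. The inequality $cx\ge\beta+1$ is a CG cut for every compact convex subset of $\{x\in Q:cx>\beta\}$, so each such subset has a refutation of length at most $q+1$. By Theorem~\ref{th:general}, $cx\le\beta$ has a CG proof from $Q$ of length $O((q+1)n^2R)$. In the cube, proving a bound on the objective directly therefore costs at most a factor $O(n^2)$ more than refuting the existence of a better solution.

\subsection{On the range of the variables}

The obstruction in Theorem~\ref{th:sep} disappears after binary expansion. Given $Q\subseteq[0,R]^n$, let $d=\ceil{\log_2(R+1)}$ and substitute $x_i=\sum_{j=0}^{d-1}2^ju_{ij}$ with $u\in[0,1]^{nd}$. A split cut in $x$ becomes a split cut in $u$. By Theorem~\ref{th:main}(i), a split proof of length $\ell$ in the original variables yields a CG proof of length $O(n^2d^2\ell)$ in the new ones. Thus every bounded pure integer program has a standard reformulation on which CG cuts polynomially simulate split cuts.

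Theorem~\ref{th:main}(ii) concerns the derivation of a prescribed cut. We do not know whether the factor $n^2$ is also needed for refutations in the cube.

\end{document}
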